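\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{model}{Model}

\title{Perturbation adjustments for attaining square-root regret in adversarial contextual bandits with an optimization oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Contextual bandit algorithms that reach their policy class only through an optimization oracle have not matched the optimal regret when costs are adversarial. With $K$ actions, $N$ policies, $T$ rounds, and contexts from a distribution that the learner can sample, the best known bound is of order $T^{2/3}(K\log N)^{1/3}$. Whether order $\sqrt T$ is possible was posed as an open problem in 2016. This paper gives an algorithm with regret $O(\sqrt{KT\log N}\,\log(KT))$ that makes polynomially many oracle calls. The rate is optimal up to logarithmic factors. We view follow-the-perturbed-leader as a randomized experiment with interference, in which the perturbations are treatments and the leader's actions are outcomes. All of the interference on a unit passes through one scalar feature of the other treatments, whose distribution can be simulated. We use this feature to predict how the leader responds to an importance-weighted cost, and to scale each perturbation inversely to its direct effect. The guarantee holds with high probability against adaptive adversaries, and it extends to contexts chosen adaptively from distributions of bounded density.
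\end{abstract}

\section{Introduction}

In a contextual bandit problem a learner repeatedly sees a context, chooses one of $K$ actions, and observes the cost of that action alone. Its \emph{regret} is the amount by which its total cost over $T$ rounds exceeds that of the best member of a class $\Pi$ of $N$ policies. The Exp4 algorithm has regret $O(\sqrt{KT\log N})$ for arbitrary contexts and costs \citep{auer2002}. A regret of order $\sqrt{KT\log N/\log K}$ cannot be avoided in general, even with i.i.d.\ data \citep{agarwal2012}.

However, Exp4 stores a weight for every policy, and useful policy classes are exponentially large. A learner is called \emph{oracle-efficient} if it accesses $\Pi$ only by solving offline cost minimization problems, and runs in time polynomial in $K$, $T$, and $\log N$. When context--cost pairs are i.i.d., \citet{dudik2011} and \citet{agarwal2014} give oracle-efficient learners with nearly optimal regret. Square-root regret is also available under a correctly specified model for the costs \citep{foster2020,neu2020,simchilevi2022}. At the other extreme, \citet{hazan2016} show that an optimization oracle does not make fully adversarial online learning efficient.

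The standard setting between these extremes has random contexts, drawn from a distribution that the learner can sample, and arbitrary costs. \citet{rakhlin2016} obtain oracle-efficient regret of order $T^{3/4}$ in this setting; see also \citet{syrgkanis2016a}. \citet{syrgkanis2016b} improve the bound to $O((KT)^{2/3}(\log N)^{1/3})$ and ask whether the rate of Exp4 can be attained. The best result of which we are aware is $O(T^{2/3}(K\log N)^{1/3})$, due to \citet{banihashem2023}. \citet{wu2024} dispense with the sampler at the price of a $T^{4/5}$ rate.

\paragraph{The difficulties of using a single perturbation scale}
The algorithms in this line of work estimate past costs by inverse propensity weighting, add random costs on simulated contexts, and pass the result to the oracle. The random costs must be large enough to mask the noise in the estimates, and they are sized for the smallest propensity that can occur. If every action is explored with probability at least $\epsilon$, exploration costs $K\epsilon T$ and the perturbation costs about $\sqrt{T\log N/\epsilon}$. No choice of $\epsilon$ improves on $T^{2/3}$. One would like to perturb each context--action pair only as much as it needs. But all of the perturbations act on a single optimizer, so changing one of them changes the propensities of the other pairs.

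\paragraph{Towards a feature-based approach}
This is a problem of interference, and our approach resembles an idea of \citet{chin2018}. To analyze a network experiment, Chin summarizes the influence of the other units on unit $i$ by features constructed from their treatments. These features are independent of the treatment of unit $i$, and their distribution can be computed by redrawing the randomization. Counterfactual outcomes are then predicted from a response surface in the features. A similar structure appears in the learner's own randomization. Here a single feature captures the interference exactly, two oracle calls compute it, and the response surface is known rather than fitted.

We make two contributions: (a) a rule that calibrates each perturbation to its direct effect, together with a Monte Carlo method for computing it, and (b) a proof that the resulting oracle-efficient learner has regret
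\[
O\big(\sqrt{KT\log N}\,\log(KT)\big).
\]
This answers the question of \citet{syrgkanis2016b} for sampled contexts, up to the logarithmic factor. The number of oracle calls per round is a polynomial of high degree in $KT$, whereas the $T^{2/3}$ algorithms need only $O(K)$ calls.

Several of our tools are borrowed. Perturbed leaders are studied by \citet{kalai2005}, and \citet{abernethy2015} analyze them in bandit problems through the curvature of the expected minimum. Perturbing on simulated contexts is the random playout method of \citet{rakhlin2012}, which \citet{block2022} and \citet{haghtalab2022} adapt to contexts of bounded density. \citet{honda2023} use perturbations with tail index two for ordinary bandits. Logarithmic barriers on action probabilities are standard \citep{agarwal2014,foster2016}, although ours is placed on the perturbation scales. Our cost estimates combine geometric resampling \citep{neu2013} with implicit exploration \citep{neu2015}.

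Section~\ref{sec:setup} states the problem and motivates the calibration informally. Section~\ref{sec:features} develops the interference features and the calibrated design. Section~\ref{sec:regret} gives the learner and its regret bound, and Section~\ref{sec:discussion} discusses what remains open. Proofs are collected in the appendix.

\section{Setup and interference in the perturbed leader}
\label{sec:setup}

Let $\cZ$ be a measurable space of contexts and let $\Pi$ be a set of $N\ge2$ measurable maps from $\cZ$ to $[K]=\{1,\dots,K\}$, where $K\ge2$. In round $t$ a context $z_t$ is drawn, and then an adversary chooses $c_t\in[0,1]^K$. The adversary may use $z_t$ and everything that happened in earlier rounds. The learner sees $z_t$, chooses $a_t$ using fresh randomness, and observes $c_t(a_t)$. The regret is
\[
\Reg_T=\sum_{t=1}^T c_t(a_t)-\min_{\pi\in\Pi}\sum_{t=1}^T c_t(\pi(z_t)).
\]

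\begin{assumption}
\label{asm:contexts}
The learner can sample from a distribution $\mu$ on $\cZ$. Given the past, the distribution of $z_t$ has density at most $\rho$ with respect to $\mu$, where $\rho\ge1$ is known.
\end{assumption}

The setting of the open problem is $\rho=1$, in which the contexts are i.i.d.\ from $\mu$. Larger $\rho$ allows an inexact sampler, or an adversary who changes the context distribution from round to round.

\begin{assumption}
\label{asm:oracle}
Given a finite list of pairs $(\xi_i,v_i)\in\cZ\times\R^K$, an oracle returns $\min_{\pi\in\Pi}\sum_i v_i(\pi(\xi_i))$.
\end{assumption}

An oracle that returns a minimizing policy also suffices. We count real arithmetic and random draws as unit operations. Throughout, logarithms are natural and
\[
\gamma=\sqrt{\frac{\rho\log N}{KT}},\qquad \ell=2+\log(KT).
\]
We assume $\gamma\le1/2$, since otherwise our regret bounds exceed $T$ and hold for every learner.

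\subsection{A synthetic experiment}

A \emph{design} is a measurable function $\sigma:\cZ\times[K]\to[\gamma,\gamma^{-1/2}]$, and $\cS$ is the set of designs. Let $L:\Pi\to\R$ be a cumulative cost, represented by a list as in Assumption~\ref{asm:oracle}. Let $f$ be a density with mean zero, which is specified in Section~\ref{sec:features}.

\begin{model}[Perturbed leader]
\label{model:leader}
Fix $L$, a design $\sigma$, and a size $1\le n\le2T$. Draw contexts $\xi_1,\dots,\xi_n$ from $\mu$ and treatments $W_{i,a}$ from $f$, for $i\in[n]$ and $a\in[K]$, all independently. The leader $\hat\pi$ is a minimizer of
\[
A(\pi)=L(\pi)+\sum_{i=1}^n\sigma(\xi_i,\pi(\xi_i))\,W_{i,\pi(\xi_i)}.
\]
The outcome of unit $(i,a)$ is $Y_{i,a}=\one\{\hat\pi(\xi_i)=a\}$.
\end{model}

Write $\E_z$ for expectation in Model~\ref{model:leader} with $\xi_1$ set equal to $z$. Define the \emph{propensity} and the \emph{direct effect} by
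\[
p_\sigma(z,a)=\E_z[Y_{1,a}],\qquad m_\sigma(z,a)=-\E_z[W_{1,a}Y_{1,a}].
\]
Thus $m_\sigma$ measures how strongly a unit's own treatment pushes the leader away from it. Both functions depend on $L$ and $n$. We drop the subscript $\sigma$ when the design is clear.

\subsection{An informal calculation}

Suppose that the learner sets $\xi_1=z_t$ and plays $\hat\pi(z_t)$. With probability $p$ it plays a given action and adds a weighted cost $h\approx1/p$ to $L$. We will show that the expected minimum of $A$ then rises by at least $hp-2h^2m/\sigma$. The first term accounts for the learner's cost. The second term is an error, whose expectation is of order
\[
\sum_a\frac{m(z_t,a)}{\sigma(z_t,a)\,p(z_t,a)}.
\]
On the other hand, a choice among $N$ policies cannot be strongly correlated with many independent treatments. This bounds the average of $\sum_a m^2/p$ by about $(\log N)/n$.

The error is linear in $m$ and the bound is quadratic. For a constant design, passing from one to the other by Cauchy--Schwarz loses a factor $(\sum_a1/p)^{1/2}$. But if
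\begin{equation}
\label{eqn:calibration}
\sigma(z,a)\,m_\sigma(z,a)=\gamma,
\end{equation}
then the error equals $\gamma^{-1}\sum_a m^2/p$. With $n$ of order $T$, it sums to about $(\log N)/\gamma$ over all rounds, however small the propensities are. The next two sections make this argument rigorous.

\section{Interference features and the calibrated design}
\label{sec:features}

Every outcome in Model~\ref{model:leader} can depend on every treatment. To summarize this dependence, let $A^{i,a}$ denote $A$ with $W_{i,a}$ replaced by zero, and define the \emph{interference feature}
\begin{equation}
\label{eqn:feature}
X_{i,a}=\min_{\pi:\,\pi(\xi_i)\ne a}A^{i,a}(\pi)-\min_{\pi:\,\pi(\xi_i)=a}A^{i,a}(\pi)\ \in[-\infty,\infty].
\end{equation}
A minimum over the empty set is $+\infty$. The feature is a function of the contexts and the other treatments, so it is independent of $W_{i,a}$.

Each minimum in~\eqref{eqn:feature} takes one oracle call. Let $S$ be the sum of the sup norms of the vectors in the list for $A^{i,a}$. Append the context $\xi_i$ with cost $-(2S+1)$ on the permitted actions and zero on the others, and add $2S+1$ to the oracle's answer. The result is the constrained minimum if it is at most $S$. Otherwise the constraint set is empty.

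\subsection{Counterfactual prediction}

We draw the treatments from the asymmetric density
\[
f(w)=\begin{cases}\kappa\,e^{-w^2/2},&w\le0,\\ \kappa\,(1+w^2)^{-3/2},&w>0,\end{cases}
\qquad \kappa=\frac1{1+\sqrt{\pi/2}}<\frac12,
\]
where $\pi$ in the formula for $\kappa$ is the usual constant. Each half-line contributes $\kappa$ to $\E|W|$, so the mean is zero. Let $F$ be the distribution function, and let
\[
M(\theta)=-\E[W\one\{W<\theta\}]=\begin{cases}\kappa\,e^{-\theta^2/2},&\theta\le0,\\ \kappa\,(1+\theta^2)^{-1/2},&\theta>0,\end{cases}
\]
with $M(\pm\infty)=0$. The functions $F$ and $M$ are our response surfaces.

\begin{proposition}
\label{prop:feature}
In Model~\ref{model:leader}, the following statements hold for all $z$ and $a$.
\begin{enumerate}[(a)]
\item Given any contexts, $Y_{i,a}=\one\{\sigma(\xi_i,a)W_{i,a}<X_{i,a}\}$ almost surely. Consequently
\[
p(z,a)=\E_z\,F\!\left(\frac{X_{1,a}}{\sigma(z,a)}\right),\qquad
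m(z,a)=\E_z\,M\!\left(\frac{X_{1,a}}{\sigma(z,a)}\right)\in[0,\tfrac12].
\]
\item For every $h\ge0$,
\[
\E_z\min_\pi\big[A(\pi)+h\one\{\pi(z)=a\}\big]-\E_z\min_\pi A(\pi)\ \ge\ \left(h\,p(z,a)-2h^2\,\frac{m(z,a)}{\sigma(z,a)}\right)_+ .
\]
\end{enumerate}
\end{proposition}

Part (b) is an extrapolation, because a weighted cost $h$ can be far larger than a typical perturbation. The heavy right tail of $f$ makes it valid for all $h$. The light left tail gives the next result, which is a weighted form of the familiar bound on the bias of a selected statistic \citep[cf.][]{russo2016}. If $p(z,a)=0$ then $m(z,a)=0$, and we read $m^2/p$ as zero.

\begin{proposition}
\label{prop:small}
For every $L$, every design, and every $1\le n\le2T$,
\[
\int\sum_{a=1}^K\frac{m(z,a)^2}{p(z,a)}\,\mu(dz)\le\frac{8\ell\log N}{n}.
\]
\end{proposition}

\subsection{Calibration}

Equation~\eqref{eqn:calibration} is a fixed point condition, since $m_\sigma$ depends on the whole design. It is also the first-order condition of a concave program. Define
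\[
\Phi_n(L,\sigma)=\E\min_\pi A(\pi)+nH(\sigma),\qquad
H(\sigma)=\gamma\int\sum_a\log\big(\sqrt\gamma\,\sigma(z,a)\big)\,\mu(dz)\le0,
\]
and let $V_n(L)=\sup_{\sigma\in\cS}\Phi_n(L,\sigma)$.

\begin{proposition}
\label{prop:calibrated}
The supremum is attained by a design $\sigma^*$, which is unique up to $\mu$-null sets. For $\mu$-almost every $z$ and every $a$, the values of $\sigma^*$ and $m=m_{\sigma^*}$ at $(z,a)$ satisfy
\[
\sigma^*m\le\gamma\qquad\text{and}\qquad\frac{m}{\sigma^*}\le\frac{m^2}{\gamma}+\gamma^2 .
\]
\end{proposition}

\subsection{Monte Carlo computation}

The design $\sigma^*$ is a function on a possibly infinite space, so it cannot be tabulated. However, Proposition~\ref{prop:feature}(a) shows that one draw of the other units gives an unbiased estimate of $m_\sigma(z,a)$ for every $(z,a)$ at once. Algorithm~\ref{alg:mc} uses such draws for stochastic gradient ascent in function space. It stores the draws and evaluates the function only on demand, much as \citet{dai2014} do for kernel methods.

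\begin{algorithm}[t]
\caption{Calibrating the design by Monte Carlo, given $L$ and $n$}
\label{alg:mc}
\begin{algorithmic}
\STATE Set $J=\lceil(4\rho KT/\gamma^4)^2\rceil$ and $\sigma_1\equiv1$
\FOR{$j=1:J$}
\STATE Draw and store fresh contexts $\xi^j_2,\dots,\xi^j_n$ and treatments $(W^j_{i,a})_{i\in[n],a\in[K]}$
\STATE Evaluate and store $\sigma_j(\xi^j_i,\cdot)$ for $i=2,\dots,n$
\STATE Let $X^j(z,a)$ denote the feature $X_{1,a}$ for this draw, with design $\sigma_j$ and $\xi_1=z$
\STATE Define, with clipping to $[\gamma,\gamma^{-1/2}]$,
\[
\sigma_{j+1}(z,a)=\operatorname{clip}\left(\sigma_j(z,a)+\frac1{\gamma^2j}\left[\frac{\gamma}{\sigma_j(z,a)}-M\!\left(\frac{X^j(z,a)}{\sigma_j(z,a)}\right)\right]\right)
\]
\ENDFOR
\RETURN $\hat\sigma=\sigma_{J+1}$, which is evaluated at any $z$ by running the recursion through the stored draws
\end{algorithmic}
\end{algorithm}

\begin{proposition}
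\label{prop:mc}
Algorithm~\ref{alg:mc} makes at most $2nKJ^2$ oracle calls, and evaluating $\hat\sigma(z,\cdot)$ at a new context takes $2KJ$ more. If $z$ is independent of the algorithm's draws and has density at most $\rho$ with respect to $\mu$, then
\[
\E\sum_a\big|p_{\hat\sigma}(z,a)-p_{\sigma^*}(z,a)\big|\le\gamma .
\]
\end{proposition}

\section{The learner and its regret}
\label{sec:regret}

Algorithm~\ref{alg:learner} recalibrates the design in every round and follows the leader of the synthetic experiment. It estimates the inverse propensity of the chosen action by repeating that experiment until the action recurs. A coin with bias $\gamma$ can stop the repetitions early.

\begin{algorithm}[t]
\caption{Following the calibrated leader}
\label{alg:learner}
\begin{algorithmic}
\STATE Set $L_0\equiv0$
\FOR{$t=1:T$}
\STATE Observe $z_t$, set $n_t=2T-t+1$, and obtain $\hat\sigma_t$ from Algorithm~\ref{alg:mc} with inputs $L_{t-1}$ and $n_t$
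\STATE Let \textsc{Draw} return $\hat\pi(z_t)$ from a fresh run of Model~\ref{model:leader} with $(L_{t-1},\hat\sigma_t,n_t)$ and $\xi_1=z_t$
\STATE Play $a_t=\textsc{Draw}$ and observe $c_t(a_t)$
\STATE Run independent trials, each of which succeeds if a Bernoulli$(\gamma)$ coin equals one or $\textsc{Draw}=a_t$
\STATE Let $G_t\ge1$ be the index of the first success, and set $h_t=c_t(a_t)G_t$
\STATE Update $L_t(\pi)=L_{t-1}(\pi)+h_t\one\{\pi(z_t)=a_t\}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:main}
Suppose Assumptions~\ref{asm:contexts} and~\ref{asm:oracle} hold. For every $\alpha\in(0,1)$, with probability at least $1-\alpha$, Algorithm~\ref{alg:learner} satisfies
\[
\Reg_T\le72\,\ell\sqrt{\rho KT\log N}+3\sqrt{KT}\,\log(2/\alpha).
\]
Moreover, $\E[\Reg_T]\le75\,\ell\sqrt{\rho KT\log N}$. In expectation, each round uses $O((KT)^{13})$ oracle calls and draws from $\mu$, and time polynomial in $K$ and $T$. Every list passed to the oracle has at most $2T+1$ entries.
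\end{theorem}

\subsection{Infinite policy classes}

The synthetic experiment sees the policies only through their actions on finitely many contexts. The size of $\Pi$ can therefore be replaced by a count of such action patterns.

\begin{corollary}
\label{cor:infinite}
Let $\Pi$ be countable, and let $N\ge2$ bound the number of distinct restrictions of $\Pi$ to any $2T$ contexts. Suppose Assumptions~\ref{asm:contexts} and~\ref{asm:oracle} hold, and that $(z_t,c_t)_{t\le T}$ is independent of the learner's randomization. Then $\E[\Reg_T]\le75\,\ell\sqrt{\rho KT\log N}$.
\end{corollary}

A class of Natarajan dimension $d\ge1$ has at most $(2TK^2)^d$ such restrictions \citep{natarajan1989}. Its regret is then of order $\sqrt{\rho KTd}$ up to logarithmic factors.

\section{Discussion}
\label{sec:discussion}

When contexts can be sampled, adversarial costs do not prevent an oracle-efficient learner from attaining the square-root rate. The argument rests on one feature of the learner's own randomization. That feature predicts the effect of a large weighted cost, and it supplies the stochastic gradients that calibrate the design.

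Several questions remain. First, the algorithm is polynomial but far from practical, since it solves the calibration problem from scratch and to high accuracy in every round. In the stochastic setting, the expensive algorithm of \citet{dudik2011} was followed by the much cheaper one of \citet{agarwal2014}, and warm starts may allow a similar improvement here. Second, we do not know whether the factor $\log(KT)$ is needed, and we make no claim that the dependence on $\rho$ is optimal.

Finally, our proof uses fresh draws from $\mu$ in every round. It does not cover a learner who has only the past contexts, because those contexts are correlated with $L_{t-1}$. Nor does it give the square-root rate in the transductive variant of the problem, in which a known set of $T$ contexts arrives in adversarial order.

\begin{thebibliography}{99}

\bibitem[Abernethy et~al.(2015)]{abernethy2015}
J.~Abernethy, C.~Lee, and A.~Tewari. Fighting bandits with a new kind of smoothness. In \emph{NeurIPS}, 2015.

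\bibitem[Agarwal et~al.(2012)]{agarwal2012}
A.~Agarwal, M.~Dud\'ik, S.~Kale, J.~Langford, and R.~E. Schapire. Contextual bandit learning with predictable rewards. In \emph{AISTATS}, 2012.

\bibitem[Agarwal et~al.(2014)]{agarwal2014}
A.~Agarwal, D.~Hsu, S.~Kale, J.~Langford, L.~Li, and R.~E. Schapire. Taming the monster: A fast and simple algorithm for contextual bandits. In \emph{ICML}, 2014.

\bibitem[Auer et~al.(2002)]{auer2002}
P.~Auer, N.~Cesa-Bianchi, Y.~Freund, and R.~E. Schapire. The nonstochastic multiarmed bandit problem. \emph{SIAM Journal on Computing}, 32(1):48--77, 2002.

\bibitem[Banihashem et~al.(2023)]{banihashem2023}
K.~Banihashem, M.~Hajiaghayi, S.~Shin, and M.~Springer. An improved relaxation for oracle-efficient adversarial contextual bandits. In \emph{NeurIPS}, 2023.

\bibitem[Block et~al.(2022)]{block2022}
A.~Block, Y.~Dagan, N.~Golowich, and A.~Rakhlin. Smoothed online learning is as easy as statistical learning. In \emph{COLT}, 2022.

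\bibitem[Chin(2018)]{chin2018}
A.~Chin. Regression adjustments for estimating the global treatment effect in experiments with interference. arXiv:1808.08683, 2018.

\bibitem[Dai et~al.(2014)]{dai2014}
B.~Dai, B.~Xie, N.~He, Y.~Liang, A.~Raj, M.-F. Balcan, and L.~Song. Scalable kernel methods via doubly stochastic gradients. In \emph{NeurIPS}, 2014.

\bibitem[Dud\'ik et~al.(2011)]{dudik2011}
M.~Dud\'ik, D.~Hsu, S.~Kale, N.~Karampatziakis, J.~Langford, L.~Reyzin, and T.~Zhang. Efficient optimal learning for contextual bandits. In \emph{UAI}, 2011.

\bibitem[Foster and Rakhlin(2020)]{foster2020}
D.~J. Foster and A.~Rakhlin. Beyond UCB: Optimal and efficient contextual bandits with regression oracles. In \emph{ICML}, 2020.

\bibitem[Foster et~al.(2016)]{foster2016}
D.~J. Foster, Z.~Li, T.~Lykouris, K.~Sridharan, and \'E.~Tardos. Learning in games: Robustness of fast convergence. In \emph{NeurIPS}, 2016.

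\bibitem[Haghtalab et~al.(2022)]{haghtalab2022}
N.~Haghtalab, Y.~Han, A.~Shetty, and K.~Yang. Oracle-efficient online learning for smoothed adversaries. In \emph{NeurIPS}, 2022.

\bibitem[Hazan and Koren(2016)]{hazan2016}
E.~Hazan and T.~Koren. The computational power of optimization in online learning. In \emph{STOC}, 2016.

\bibitem[Honda et~al.(2023)]{honda2023}
J.~Honda, S.~Ito, and T.~Tsuchiya. Follow-the-perturbed-leader achieves best-of-both-worlds for bandit problems. In \emph{ALT}, 2023.

\bibitem[Kalai and Vempala(2005)]{kalai2005}
A.~Kalai and S.~Vempala. Efficient algorithms for online decision problems. \emph{Journal of Computer and System Sciences}, 71(3):291--307, 2005.

\bibitem[Natarajan(1989)]{natarajan1989}
B.~K. Natarajan. On learning sets and functions. \emph{Machine Learning}, 4:67--97, 1989.

\bibitem[Nemirovski et~al.(2009)]{nemirovski2009}
A.~Nemirovski, A.~Juditsky, G.~Lan, and A.~Shapiro. Robust stochastic approximation approach to stochastic programming. \emph{SIAM Journal on Optimization}, 19(4):1574--1609, 2009.

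\bibitem[Neu(2015)]{neu2015}
G.~Neu. Explore no more: Improved high-probability regret bounds for non-stochastic bandits. In \emph{NeurIPS}, 2015.

\bibitem[Neu and Bart\'ok(2013)]{neu2013}
G.~Neu and G.~Bart\'ok. An efficient algorithm for learning with semi-bandit feedback. In \emph{ALT}, 2013.

\bibitem[Neu and Olkhovskaya(2020)]{neu2020}
G.~Neu and J.~Olkhovskaya. Efficient and robust algorithms for adversarial linear contextual bandits. In \emph{COLT}, 2020.

\bibitem[Rakhlin and Sridharan(2016)]{rakhlin2016}
A.~Rakhlin and K.~Sridharan. BISTRO: An efficient relaxation-based method for contextual bandits. In \emph{ICML}, 2016.

\bibitem[Rakhlin et~al.(2012)]{rakhlin2012}
A.~Rakhlin, O.~Shamir, and K.~Sridharan. Relax and randomize: From value to algorithms. In \emph{NeurIPS}, 2012.

\bibitem[Russo and Zou(2016)]{russo2016}
D.~Russo and J.~Zou. Controlling bias in adaptive data analysis using information theory. In \emph{AISTATS}, 2016.

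\bibitem[Simchi-Levi and Xu(2022)]{simchilevi2022}
D.~Simchi-Levi and Y.~Xu. Bypassing the monster: A faster and simpler optimal algorithm for contextual bandits under realizability. \emph{Mathematics of Operations Research}, 47(3):1904--1931, 2022.

\bibitem[Syrgkanis et~al.(2016a)]{syrgkanis2016a}
V.~Syrgkanis, A.~Krishnamurthy, and R.~E. Schapire. Efficient algorithms for adversarial contextual learning. In \emph{ICML}, 2016a.

\bibitem[Syrgkanis et~al.(2016b)]{syrgkanis2016b}
V.~Syrgkanis, H.~Luo, A.~Krishnamurthy, and R.~E. Schapire. Improved regret bounds for oracle-based adversarial contextual bandits. In \emph{NeurIPS}, 2016b.

\bibitem[Wu et~al.(2024)]{wu2024}
C.~Wu, J.~Sima, and W.~Szpankowski. Oracle-efficient hybrid online learning with unknown distribution. In \emph{COLT}, 2024.

\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sec:features}}

We first record the properties of the treatment distribution that we need.

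\begin{lemma}
\label{lem:density}
Let $W$ have density $f$.
\begin{enumerate}[(a)]
\item $F(\theta)-F(\theta-u)\le4uM(\theta)$ for all $u\ge0$ and $\theta\in[-\infty,\infty]$.
\item $\psi(\lambda):=\log\E e^{-\lambda W}\le\ell\lambda^2+1/(4T)$ for all $\lambda\ge0$.
\item For $s,s'\ge\gamma$, the densities of $sW$ and $s'W$ are within $2|s-s'|/\gamma$ in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both sides vanish when $\theta=\pm\infty$. If $\theta\le0$, then $f$ increases up to $\theta$, so the left side is at most $uf(\theta)=uM(\theta)$.

Now let $\theta>0$. The maximum of $(1+w^2)^{3/2}e^{-w^2/2}$ is $3^{3/2}/e<2$, so $f(w)\le2\kappa(1+w^2)^{-3/2}$ on the whole line. An antiderivative of $(1+w^2)^{-3/2}$ is $w/\sqrt{1+w^2}$, the second coordinate of the unit vector along $(1,w)$. Put $v=(1,\theta)$ and $v'=(1,\theta-u)$. Then
\[
F(\theta)-F(\theta-u)\le2\kappa\left|\frac{v}{|v|}-\frac{v'}{|v'|}\right|\le\frac{4\kappa|v-v'|}{|v|}=4uM(\theta).
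\]

(b) Since $\E W=0$, we have $\E e^{-\lambda W}=1+\E[e^{-\lambda W}-1+\lambda W]$. The negative half-line contributes at most
\[
\kappa\int_0^\infty(e^{\lambda y}+e^{-\lambda y}-2)e^{-y^2/2}\,dy
=\kappa\sqrt{2\pi}\,(e^{\lambda^2/2}-1)\le2(e^{\lambda^2/2}-1)\le e^{\lambda^2}-1
\]
to the last expectation. On the positive half-line we use $e^{-u}-1+u\le\min(u^2/2,u)$ and split the integral at $\sqrt T$. The contribution is at most
\[
\frac12\left[\frac{\lambda^2}{2}\big(1+\log\sqrt T\big)+\frac{\lambda}{\sqrt T}\right]
\le\frac{\lambda^2}{4}\big(2+\log\sqrt T\big)+\frac1{4T}=:r.
\]
Hence $\E e^{-\lambda W}\le e^{\lambda^2}+r\le e^{\lambda^2+r}$. The claim follows because $\frac32+\frac18\log T\le\ell$.

(c) The derivative of $s^{-1}f(\cdot/s)$ with respect to $s$ has $L^1$ norm at most $s^{-1}\int(f(w)+|wf'(w)|)\,dw$. Since $wf'(w)\le0$, integration by parts gives $\int|wf'(w)|\,dw=1$. The norm is therefore at most $2/\gamma$, and we integrate from $s$ to $s'$.
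\end{proof}

\subsection{Proof of Proposition~\ref{prop:feature}}

\begin{proof}
(a) The treatment $W_{i,a}$ adds $\sigma(\xi_i,a)W_{i,a}$ to the score of every policy with $\pi(\xi_i)=a$, and it leaves the other scores unchanged. So every minimizer chooses $a$ at $\xi_i$ if this amount is below $X_{i,a}$, and none does if it is above. Equality has probability zero, because $W_{i,a}$ has a density and is independent of $X_{i,a}$. Conditioning on $X_{1,a}$ gives the two formulas.

(b) Write $s=\sigma(z,a)$, $X=X_{1,a}$, and $W=W_{1,a}$. The extra cost raises the minimum by $\min\{h,(X-sW)_+\}$, including when $X=\pm\infty$. This quantity is nonnegative. By independence and Lemma~\ref{lem:density}(a), its expectation is
\[
\int_0^h\E_z\,F\!\left(\frac{X-u}{s}\right)du
\ge\int_0^h\left(p(z,a)-\frac{4u}{s}\,m(z,a)\right)du
=h\,p(z,a)-\frac{2h^2}{s}\,m(z,a).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

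\begin{proof}
Let $\lambda:\cZ\times[K]\to[0,\infty)$ be bounded and measurable, and put
\[
R(\pi)=\sum_{i=1}^n\Big[-\lambda(\xi_i,\pi(\xi_i))\,W_{i,\pi(\xi_i)}-\psi\big(\lambda(\xi_i,\pi(\xi_i))\big)\Big].
\]
Given the contexts, $e^{R(\pi)}$ has mean one for each fixed $\pi$. Jensen's inequality gives
\[
\E R(\hat\pi)\le\E\log\sum_\pi e^{R(\pi)}\le\log N .
\]
By Proposition~\ref{prop:feature}(a), the outcomes almost surely do not depend on how ties are broken, so the indices $i$ are exchangeable. Therefore
\[
\E R(\hat\pi)=\sum_{i,a}\E\Big[Y_{i,a}\big(-\lambda(\xi_i,a)W_{i,a}-\psi(\lambda(\xi_i,a))\big)\Big]
=n\int\sum_a\big(\lambda m-p\,\psi(\lambda)\big)\,d\mu .
\]
Now use Lemma~\ref{lem:density}(b), together with $\sum_ap(z,a)=1$ and $n\le2T$, to obtain
\[
n\int\sum_a(\lambda m-\ell p\lambda^2)\,d\mu\le\log N+\frac12\le2\log N .
\]
Take $\lambda=\min\{k,m/(2\ell p)\}$ where $p>0$, and $\lambda=0$ elsewhere. Then $\lambda m-\ell p\lambda^2\ge\lambda m/2$, and $\lambda m/2$ increases to $m^2/(4\ell p)$ as $k\to\infty$. Monotone convergence finishes the proof.
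\end{proof}

\subsection{Proof of Proposition~\ref{prop:calibrated}}

\begin{proof}
We work in the Hilbert space with inner product $\ip{u}{v}=\int\sum_au(z,a)v(z,a)\,\mu(dz)$. The set $\cS$ is closed, bounded, and convex. The term $\E\min A$ is concave in $\sigma$, and it is Lipschitz because $\E|W|<\infty$. The term $H$ is Lipschitz and strictly concave on $\cS$. So $\Phi_n(L,\cdot)$ is weakly upper semicontinuous on a weakly compact set, and it has a unique maximizer $\sigma^*$.

Write $A_\sigma$ for the score under design $\sigma$. Evaluating $A_{\sigma'}$ at the leader for $\sigma$ gives
\begin{equation}
\label{eqn:supergradient}
\E\min A_{\sigma'}\le\E\min A_\sigma-n\ip{m_\sigma}{\sigma'-\sigma}.
\end{equation}
Hence $g_\sigma=\gamma/\sigma-m_\sigma$ is a supergradient of $\Phi_n(L,\cdot)/n$ at $\sigma$.

Fix $\sigma\in\cS$ and let $\sigma_\epsilon=\sigma^*+\epsilon(\sigma-\sigma^*)$ for $0<\epsilon\le1$. Then
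\[
0\le\Phi_n(L,\sigma^*)-\Phi_n(L,\sigma_\epsilon)\le-n\epsilon\ip{g_{\sigma_\epsilon}}{\sigma-\sigma^*}.
\]
Each feature is either continuous in $\epsilon$ or equal to a fixed infinite value, and $M$ is bounded and continuous. So $g_{\sigma_\epsilon}\to g_{\sigma^*}$ pointwise and boundedly as $\epsilon\to0$, by Proposition~\ref{prop:feature}(a). We conclude that
\begin{equation}
\label{eqn:first-order}
\ip{g_{\sigma^*}}{\sigma-\sigma^*}\le0\qquad\text{for all }\sigma\in\cS .
\end{equation}

Choose $\sigma=\gamma^{-1/2}$ where $g_{\sigma^*}>0$, and $\sigma=\gamma$ elsewhere. Every term of the integrand in~\eqref{eqn:first-order} is then nonnegative, so it vanishes almost everywhere. Thus $g_{\sigma^*}>0$ forces $\sigma^*=\gamma^{-1/2}$, and $g_{\sigma^*}<0$ forces $\sigma^*=\gamma$. The second case cannot occur, because $\sigma^*=\gamma$ gives $g_{\sigma^*}=1-m>0$.

It follows that $\sigma^*m\le\gamma$, with equality unless $\sigma^*=\gamma^{-1/2}$. If equality holds, then $m/\sigma^*=m^2/\gamma$. Otherwise $m/\sigma^*\le\gamma/(\sigma^*)^2=\gamma^2$.
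\end{proof}

\subsection{Proof of Proposition~\ref{prop:mc}}

\begin{proof}
Given $\sigma_j(z,\cdot)$ and the values stored with draw $j$, the $K$ features $X^j(z,\cdot)$ take $2K$ oracle calls. So evaluating any iterate at one context takes at most $2KJ$ calls. The algorithm makes at most $nJ$ such evaluations.

For accuracy we use the usual stochastic approximation recursion \citep{nemirovski2009}. Adding~\eqref{eqn:supergradient} to the same inequality with the designs exchanged gives $\ip{m_\sigma-m_{\sigma^*}}{\sigma-\sigma^*}\ge0$. Since $\sigma\sigma^*\le1/\gamma$, we also have $(\gamma/\sigma-\gamma/\sigma^*)(\sigma-\sigma^*)\le-\gamma^2(\sigma-\sigma^*)^2$ pointwise. Combining these facts with~\eqref{eqn:first-order} yields
\[
\ip{g_\sigma}{\sigma-\sigma^*}\le-\gamma^2\|\sigma-\sigma^*\|^2\qquad\text{for all }\sigma\in\cS .
\]
The bracket in the update of Algorithm~\ref{alg:mc} lies in $[-1,1]$, so its squared norm is at most $K$. By Proposition~\ref{prop:feature}(a), its mean given the earlier draws is $g_{\sigma_j}$. Clipping does not increase the distance to $\sigma^*$. Hence $e_j=\E\|\sigma_j-\sigma^*\|^2$ satisfies
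\[
e_{j+1}\le\Big(1-\frac2j\Big)e_j+\frac{K}{\gamma^4j^2}.
\]
This gives $e_2\le K/\gamma^4$. For $j\ge2$ we have $\frac{j-2}{j(j-1)}+\frac1{j^2}\le\frac1j$, so induction gives $e_{j+1}\le K/(\gamma^4j)$. By Cauchy--Schwarz, the function $D(z)=\sum_a|\hat\sigma(z,a)-\sigma^*(z,a)|$ satisfies
\[
\E\int D\,d\mu\le\frac{K}{\gamma^2\sqrt J}.
\]

Given the contexts, the leader's action at $\xi_1$ is a function of the independent variables $\sigma(\xi_i,a)W_{i,a}$. The $L^1$ distance between product distributions is at most the sum of the distances between their factors. Lemma~\ref{lem:density}(c) therefore gives
\[
\sum_a|p_{\hat\sigma}(z,a)-p_{\sigma^*}(z,a)|\le\frac2\gamma\Big(D(z)+(n-1)\int D\,d\mu\Big).
\]
Take expectations and use $\rho+n-1\le2\rho T$. The result is at most $4\rho KT/(\gamma^3\sqrt J)\le\gamma$.
\end{proof}

\section{Proofs for Section~\ref{sec:regret}}

\subsection{Proof of Theorem~\ref{thm:main}}

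The following lemma describes the effect of one update on $V$.

\begin{lemma}
\label{lem:step}
Fix $L$ and $2\le n\le2T$. Let $\sigma^*$ be the calibrated design, with propensity $p$ and direct effect $m$. For $\mu$-almost every $z$, every $a$, and every $h\ge0$, the cost $L'(\pi)=L(\pi)+h\one\{\pi(z)=a\}$ satisfies
\[
V_{n-1}(L')\ge V_n(L)-K\gamma+Q,\qquad\text{where }Q=\left(h\,p(z,a)-2h^2\frac{m(z,a)}{\sigma^*(z,a)}\right)_+ .
\]
\end{lemma}

\begin{proof}
Use the design $\sigma^*$ throughout. Let $U_z(L)=\E_z\min A$, and let $U(L)$ be the expected minimum when the term $i=1$ is deleted from $A$. The deleted term has mean zero and the minimum is concave. Jensen's inequality thus gives
\[
U(L')\ge U_z(L'),\qquad U(L)\ge\int U_\xi(L)\,\mu(d\xi)=V_n(L)-nH(\sigma^*).
\]
Next, split $A(\hat\pi)$ into the term $i=1$ and the rest, and bound the rest by its minimum. By Proposition~\ref{prop:calibrated},
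\[
U_z(L)\ge U(L)-\sum_b\sigma^*(z,b)\,m(z,b)\ge U(L)-K\gamma .
\]
Proposition~\ref{prop:feature}(b) gives $U_z(L')\ge U_z(L)+Q$. Chaining these inequalities, we find
\[
V_{n-1}(L')\ge U(L')+(n-1)H(\sigma^*)\ge V_n(L)-K\gamma+Q-H(\sigma^*).
\]
The claim follows because $H\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $B=\sqrt{\rho KT\log N}$, so that $B=KT\gamma=(\rho\log N)/\gamma$. In round $t$, let $\sigma_a$, $p_a$, and $m_a$ be the values at $(z_t,a)$ of the exact calibrated design for $(L_{t-1},n_t)$, its propensity, and its direct effect. The distribution of $z_t$ is absolutely continuous with respect to $\mu$, so Proposition~\ref{prop:calibrated} and Lemma~\ref{lem:step} apply at $z_t$ almost surely. Define
\[
\hat p_a=p_{\hat\sigma_t}(z_t,a),\qquad q_a=\gamma+(1-\gamma)\hat p_a,\qquad
\delta_t=\sum_a|\hat p_a-p_a|,\qquad I_t=\{a:\hat p_a\ge p_a/2\},
\]
and
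\[
Q_t=\one\{a_t\in I_t\}\left(h_tp_{a_t}-2h_t^2\,\frac{m_{a_t}}{\sigma_{a_t}}\right)_+ .
\]

\emph{Step 1: The sum of the $Q_t$.}
Jensen's inequality and $H\le0$ give $V_T(L_T)\le\min_\pi L_T(\pi)$. To bound $V_{2T}(0)$, use the design $\sigma\equiv\gamma$. The negative part of each treatment has mean $\kappa<1/2$, and $\log(1/\gamma)\le\ell/2$. Hence
\[
V_{2T}(0)\ge-KT\gamma-3KT\gamma\log(1/\gamma)\ge-(1+\tfrac32\ell)B .
\]
Summing Lemma~\ref{lem:step} over the rounds gives, almost surely,
\begin{equation}
\label{eqn:telescope}
\sum_{t=1}^TQ_t\le\min_\pi L_T(\pi)+(2+\tfrac32\ell)B .
\end{equation}

\emph{Step 2: The learner's cost.}
Let $\E'$ denote expectation given the past, $z_t$, $c_t$, and $\hat\sigma_t$. Under this conditioning, $a_t=a$ has probability $\hat p_a$. Given also $a_t=a$, the variable $G_t$ is geometric with success probability $q_a\ge\max(\hat p_a,\gamma)$. Therefore
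\begin{equation}
\label{eqn:moments}
\E'[h_t\one\{a_t=a\}]=c_t(a)\frac{\hat p_a}{q_a},\qquad
\E'[h_t^2\one\{a_t=a\}]\le\frac{2\hat p_a}{q_a^2}\le\frac2{q_a}.
\end{equation}
We have $\sum_{a\notin I_t}p_a\le2\delta_t$ and $\hat p_a(1-\hat p_a/q_a)\le\gamma$. It follows that
\[
\sum_{a\in I_t}c_t(a)\,p_a\frac{\hat p_a}{q_a}\ge\sum_ac_t(a)\frac{\hat p_a^2}{q_a}-3\delta_t\ge\E'[c_t(a_t)]-K\gamma-3\delta_t .
\]
For $a\in I_t$ we have $q_a\ge\max(p_a/2,\gamma)$, so Proposition~\ref{prop:calibrated} gives
\[
\frac{4m_a}{q_a\sigma_a}\le\frac{8m_a^2}{\gamma p_a}+4\gamma .
\]
Let $\Delta_t=c_t(a_t)-Q_t$. Dropping the positive part in $Q_t$ and using the last three displays, we obtain
\[
\E'[\Delta_t]\le5K\gamma+3\delta_t+\frac8\gamma\sum_a\frac{m_a^2}{p_a}.
\]
Now condition on the past alone. Assumption~\ref{asm:contexts}, Propositions~\ref{prop:small} and~\ref{prop:mc}, and $n_t\ge T$ give
\begin{equation}
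\label{eqn:drift}
\E[\Delta_t\mid\text{past}]\le5K\gamma+3\gamma+\frac{64\rho\ell\log N}{\gamma T}.
\end{equation}

We also have $\Delta_t\le1$, and by~\eqref{eqn:moments},
\[
\E'[\Delta_t^2]\le1+\E'[Q_t^2]\le1+\sum_{a\in I_t}\frac{2p_a^2}{q_a}\le5 .
\]
Since $e^u\le1+u+u^2$ for $u\le1$, it follows that
\[
\E[e^{\gamma\Delta_t}\mid\text{past}]\le\exp\big(\gamma\,\E[\Delta_t\mid\text{past}]+5\gamma^2\big).
\]
Iterate this bound over $t$ and apply Markov's inequality. Using~\eqref{eqn:drift} and $8\gamma T\le4B$, we find that with probability at least $1-\alpha/2$,
\begin{equation}
\label{eqn:learner}
\sum_{t=1}^T\Delta_t\le(9+64\ell)B+\frac{\log(2/\alpha)}{\gamma}.
\end{equation}

\emph{Step 3: The comparator's cost.}
Fix $\pi$ and let $a=\pi(z_t)$. Suppose that $\hat p_a>0$. Since $1-q_a=(1-\gamma)(1-\hat p_a)$, summing a geometric series gives
\[
\E'[e^{\gamma G_t}\mid a_t=a]\le\E'[(1-\gamma)^{-G_t}\mid a_t=a]=\frac{q_a}{(1-\gamma)\hat p_a}=1+\frac{\gamma}{(1-\gamma)\hat p_a}.
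\]
Convexity gives $e^{cu}-1\le c(e^u-1)$ for $c\in[0,1]$. Because $\gamma\le1/2$, we obtain
\[
\E'\exp\big(\gamma h_t\one\{a_t=a\}\big)\le1+\frac{\gamma\,c_t(a)}{1-\gamma}\le\exp\big(\gamma\,c_t(a)+2\gamma^2\big).
\]
This also holds when $\hat p_a=0$, as the left side is then one. Iterate over $t$, apply Markov's inequality, and take a union bound over $\Pi$. With probability at least $1-\alpha/2$, every $\pi$ satisfies
\begin{equation}
\label{eqn:comparator}
L_T(\pi)-\sum_{t=1}^Tc_t(\pi(z_t))\le2\gamma T+\frac{\log(2N/\alpha)}{\gamma}\le2B+\frac{\log(2/\alpha)}{\gamma}.
\end{equation}

\emph{Step 4: The regret.}
Add~\eqref{eqn:telescope}, \eqref{eqn:learner}, and~\eqref{eqn:comparator}. Since $\ell\ge2$, with probability at least $1-\alpha$ we have
\[
\Reg_T\le(13+65.5\,\ell)B+\frac{2\log(2/\alpha)}{\gamma}\le72\,\ell B+\frac{2\log(2/\alpha)}{\gamma}.
\]
The first claim follows from $2/\gamma\le3\sqrt{KT}$. Integrating this quantile bound over $\alpha\in(0,1)$ and using $1/\gamma\le B/\log2$ gives
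\[
\E[\Reg_T]\le72\,\ell B+\frac{2(1+\log2)}{\gamma}\le75\,\ell B .
\]

\emph{Step 5: Computation.}
The definition of $\gamma$ gives $J=O((KT)^6)$. By Proposition~\ref{prop:mc}, calibration takes $O(KTJ^2)=O((KT)^{13})$ oracle calls. A call to \textsc{Draw} evaluates $\hat\sigma_t$ at $n_t$ contexts, and then reads off the leader's action from $K$ features by Proposition~\ref{prop:feature}(a). This takes $O(KTJ)$ oracle calls, and the expected number of calls to \textsc{Draw} in a round is at most $1+1/\gamma\le J$. The expected number of draws from $\mu$ is $O(TJ)$. Each list has at most $(t-1)+n_t+1=2T+1$ entries, and the remaining work per oracle call is polynomial in $K$ and $T$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:infinite}}

\begin{proof}
Every score depends on finitely many contexts, so it takes finitely many values and its minima are attained. The size of $\Pi$ enters the preceding proofs only in Proposition~\ref{prop:small} and in Step 3. In the former, $R(\pi)$ depends only on the restriction of $\pi$ to $\xi_1,\dots,\xi_n$. We may therefore sum over at most $N$ restrictions, conditionally on the contexts. So~\eqref{eqn:telescope} and~\eqref{eqn:drift} remain valid, and they give
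\[
\E\sum_{t=1}^Tc_t(a_t)\le\E\min_\pi L_T(\pi)+75\,\ell B .
\]
In place of Step 3, condition on the whole sequence $(z_t,c_t)_{t\le T}$ and let $\pi^*$ be a best policy for it. By independence, \eqref{eqn:moments} still holds under this conditioning. Since $\hat p_a\le q_a$, the conditional mean of $L_T(\pi^*)$ is at most $\sum_tc_t(\pi^*(z_t))$, which proves the claim.
\end{proof}

\end{document}
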